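\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{assert}[thm]{Assertion}
\numberwithin{equation}{section}

\title[Finite and infinite projections in a crossed product]{A free minimal action whose crossed product has a finite and an infinite projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

R\o rdam discovered in \cite{R1} and \cite{R2} that a sufficiently regular simple $C^*$-algebra becomes purely infinite when it is crossed by an endomorphism or automorphism without invariant traces. Thomsen, \cite{Th}, proved a theorem of this kind for unital AH-algebras with slow dimension growth, asking only the crossed product to be simple. His aim was to recognise the purely infinite algebras among those that come from local homeomorphisms; see \cite{GHK} for recent work on these. Behind such results lies a general question. Must a simple $C^*$-algebra defined by a topological dynamical system be purely infinite when the system has no invariant measure? In other words, are these algebras always either stably finite or purely infinite?

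For arbitrary simple $C^*$-algebras the dichotomy fails, by \cite{R3}. Keuppens and Mart\'inez, \cite{KM}, have described R\o rdam's counterexample by an \'etale groupoid, but its unit space has infinite dimension. For zero-dimensional spaces the known results are affirmative. R\o rdam and Sierakowski, \cite{RS}, B\"onicke and Li, \cite{BL}, and Rainone and Sims, \cite{RaS}, obtained the dichotomy under the hypothesis that the type semigroup is almost unperforated. Elek and Tim\'ar, \cite{ET}, and Liu, Ma and Wu, \cite{LMW}, have shown that no such hypothesis is needed for amenable systems. Without amenability the hypothesis can fail, as Boldrini and Prasad proved in \cite{BP}. They also showed that the crossed product can be purely infinite in spite of this, so the question about the $C^*$-algebras was left open.

We show that the answer is negative, even for free actions of groups. The \emph{non-compact Cantor set} below is the Cantor set with one point removed.

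\begin{thm}\label{main} There is a finitely generated group $\Gamma$ with a free minimal action on the non-compact Cantor set $Y$ such that
\begin{enumerate}
\item[i)] there is no non-zero invariant Radon measure on $Y$, and
\item[ii)] the simple $C^*$-algebra $C_0(Y)\rtimes_r\Gamma$ contains an infinite projection and a non-zero finite projection, both in $C_0(Y)$.
\end{enumerate}
In particular $C_0(Y)\rtimes_r\Gamma$ is neither stably finite nor purely infinite.
\end{thm}

If $1_U$ is the finite projection, the full corner it cuts out is the reduced $C^*$-algebra of the orbit relation restricted to $U$. This gives a unital example.

\begin{cor}\label{corner} There is a minimal \'etale equivalence relation on the compact Cantor set whose reduced $C^*$-algebra is simple and finite, but not stably finite.
\end{cor}

Thus amenability cannot be removed from the dichotomy which follows from \cite{ET} and \cite{LMW}, and a diagonal with Cantor spectrum does not prevent a simple $C^*$-algebra from having both finite and infinite projections. By those two papers our algebras cannot be nuclear. Free minimal actions on the non-compact Cantor set with purely infinite crossed products were constructed in \cite{KMR}. Our argument does not decide whether a group acting on a \emph{compact} Cantor set can violate the dichotomy; in Corollary \ref{corner} the group acts only partially.

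The proof has three steps. First we show that for an action of a free group on a zero-dimensional space, a failure of comparison in the dynamics survives in the \emph{full} crossed product. The obstruction is a Chern class, following Villadsen, \cite{V}, and R\o rdam, \cite{R3}, but the vector bundles live on an auxiliary space. This step is related to a question of Ara and Goodearl, \cite{AG}, about projections in $C^*$-algebras of separated graphs. We apply it to paradoxical actions in the spirit of \cite{AE}, built from monoid-valued measures as in \cite{BP}. Next we approximate the full crossed product by finite graphs, much as Willett, \cite{Wi}, used a theorem of Lubotzky and Shalom, \cite{LuS}. For each operator which might show that $1_U$ is infinite, this gives a finite graph on which the operator fails to do so. Finally we arrange that each of these graphs recurs throughout all the later ones, and we embed them all in one Cayley graph. For this we adapt Gromov's graphical small cancellation, \cite{Gr}, \cite{Ol}, \cite{Gru}, and Osajda's labellings, \cite{Os}, to nested graphs.

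\section{Comparison in full crossed products by free groups}

All monoids are commutative, and $a\le b$ means that $a+c=b$ for some $c$. We let $0\in\mathbb N$, and write $|w|$ for the sum of the coordinates of $w\in\mathbb Z^s$. Murray--von Neumann equivalence and subequivalence are written $\sim$ and $\preceq$, and $1_n$ is the unit matrix of size $n$.

\begin{defn} Let $X$ be a zero-dimensional compact metric space and $M$ a monoid. An \emph{$M$-valued measure} on $X$ is a map $m$ from the clopen sets to $M$ such that $m(\emptyset)=0$ and $m(P\sqcup Q)=m(P)+m(Q)$.
\end{defn}

The goal of this section is the following.

\begin{prop}\label{full} Let a finitely generated free group $F$ act on a non-empty zero-dimensional compact metric space $X$, preserving an $M$-valued measure $m$. Let $n,N\ge1$. If $1_n\preceq 1_N$ over the full crossed product $C(X)\rtimes F$, then $n\,m(X)\le N\,m(X)$.
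\end{prop}

The proof requires vector bundles which satisfy prescribed relations and avoid a prescribed inequality. Their Chern classes come from two lemmas in commutative algebra.

\begin{lemma}\label{glue} Let $I_1,\dots,I_r$ be ideals in a commutative Noetherian ring, and let $K\ge1$. There is a $K'\ge K$ with the following property: If $g_i-g_j\in(I_i+I_j)^{K'}$ for all $i,j$, then there is a $g$ such that $g-g_i\in I_i^K$ for all $i$.
\end{lemma}
\begin{pro}
\end{pro}
\begin{proof} We use induction on $r$, the case $r=1$ being trivial. For ideals $J,J'$ the Artin--Rees lemma gives $J^N\cap J'\subseteq J^{2K}J'$ when $N$ is large. Set $I=I_1\cdots I_{r-1}$. By repeated use of this fact there is an $N\ge K$ such that
$$
\bigcap_{i<r}(I_i+I_r)^N\subseteq\prod_{i<r}(I_i+I_r)^{2K}\subseteq(I+I_r)^{2K}\subseteq I^K+I_r^K .
$$
If $K'\ge N$ is large enough, the induction hypothesis provides a $g'$ with $g'-g_i\in I_i^N$ for $i<r$. Then $g'-g_r$ lies in the intersection on the left, so $g'-g_r=x+y$ with $x\in I^K$ and $y\in I_r^K$. Take $g=g'-x$.
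\end{proof}

\begin{lemma}\label{laurent} Let $\mathcal H$ be a family of non-empty subsets of $\{1,\dots,n\}$ which is closed under disjoint unions and does not contain $\{1,\dots,n\}$. There is a $G\in\mathbb Q[t_1^{\pm1},\dots,t_n^{\pm1}]$ such that
\begin{enumerate}
\item[i)] $G(t,\dots,t)=t^{-1}$, and
\item[ii)] for each $J\in\mathcal H$, no negative power of $t$ remains after substituting $t$ for all $t_j$, $j\in J$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $\mathcal P=\mathbb Q[t_1,\dots,t_n]$ and let $\mathcal L$ be the ring of Laurent polynomials. For a partition $\pi$ of $\{1,\dots,n\}$, let $I_\pi\subseteq\mathcal P$ be the ideal generated by the $t_i-t_j$ with $i,j$ in the same part. Let $\mathcal O_\pi\subseteq\mathcal L$ be obtained from $\mathcal P$ by inverting each $t_i$ whose part is not in $\mathcal H$. We write $\rho>\pi$ when $\rho$ is strictly coarser than $\pi$. Then $I_\pi+I_\rho=I_{\pi\vee\rho}$. The quotients $I_\rho^j/I_\rho^{j+1}$ are free over the domain $\mathcal P/I_\rho$, so no $t_i$ is a zero divisor on $\mathcal P/I_\rho^K$. Hence
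\begin{equation}\label{sat}
I_\rho^K\mathcal L\cap\mathcal O_\pi=I_\rho^K\mathcal O_\pi .
\end{equation}
Moreover,
\begin{equation}\label{coarse}
\mathcal O_\rho\subseteq\mathcal O_\pi+I_\rho^K\mathcal L\qquad\text{when }\rho>\pi .
\end{equation}
Indeed, a part of $\rho$ which is not in $\mathcal H$ contains a part of $\pi$ which is not in $\mathcal H$. If $j$ is in the former and $i$ in the latter, then $t_j^{-1}\equiv\sum_{l<K}t_i^{-l-1}(t_i-t_j)^l$ modulo $I_\rho^K\mathcal L$.

List the partitions as $\pi_1,\pi_2,\dots$ with non-decreasing numbers of parts. We prove by induction on $r$ that for every $K\ge1$ there is a $G$ satisfying i) and
\begin{equation}\label{jets}
G\in\mathcal O_{\pi_i}+I_{\pi_i}^K\mathcal L,\qquad i\le r .
\end{equation}
For $r=1$ take $G=t_1^{-1}$; here $\mathcal O_{\pi_1}=\mathcal L$. For the induction step let $\pi=\pi_{r+1}$, choose $K''\gg K'\gg K$, and let $G$ satisfy i) and (\ref{jets}) with exponent $K''$. Every $\rho>\pi$ is among $\pi_1,\dots,\pi_r$, so by (\ref{coarse}) there is a $g_\rho\in\mathcal O_\pi$ with $G-g_\rho\in I_\rho^{K''}\mathcal L$. By (\ref{sat}) we have $g_\rho-g_{\rho'}\in(I_\rho+I_{\rho'})^{K''}\mathcal O_\pi$. Lemma \ref{glue}, in the ring $\mathcal O_\pi$, now gives one $g\in\mathcal O_\pi$ such that $G-g\in I_\rho^{K'}\mathcal L$ for all $\rho>\pi$. This applies to $\rho=\pi\vee\pi_i$ for each $i\le r$. A second use of Lemma \ref{glue}, in the ring $\mathcal L$, gives a $G'$ with
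$$
G'-g\in I_\pi^K\mathcal L\qquad\text{and}\qquad G'-G\in I_{\pi_i}^K\mathcal L,\quad i\le r .
$$
The congruence for $i=1$ preserves i), and the induction is complete. Condition ii) follows from (\ref{jets}) for the partition which consists of $J$ and singletons.
\end{proof}

\begin{lemma}\label{bundles} Let $\Sigma\subseteq\mathbb N^s$ be a finitely generated submonoid, and let $a,b\in\Sigma$ be such that $c=b-a\in\mathbb N^s\setminus\Sigma$. There are complex vector bundles $E(w)$, $w\in\Sigma$, over a compact Hausdorff space such that $E(w+w')\simeq E(w)\oplus E(w')$ for all $w,w'$, while $E(a)$ is not isomorphic to a subbundle of $E(b)$.
\end{lemma}
\begin{proof} a) We first find a commutative $\mathbb Q$-algebra $R$, an integer $d\ge1$ and polynomials $f_1,\dots,f_s\in1+zR[z]$ such that, with $f^w=\prod_if_i^{w_i}$,
\begin{equation}\label{degrees}
\deg f^w\le d|w|\quad\text{for }w\in\Sigma,\qquad\deg f^c>d|c| .
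\end{equation}
Let $n=|c|$, and divide $\{1,\dots,n\}$ into sets $C_1,\dots,C_s$ of sizes $c_1,\dots,c_s$. The \emph{type} of a subset $J$ is the vector $(\#(J\cap C_i))_i$. Apply Lemma \ref{laurent} to the family $\mathcal H$ of non-empty sets with type in $\Sigma$, and let $K$ bound the absolute values of the exponents in $G$.

Let $R_0$ be the commutative $\mathbb Q$-algebra with generators $e_{j,k}$, $1\le j\le n$, $-K\le k\le K$, and relations $e_{j,k}e_{j,l}=0$ for all $j,k,l$. Set $\zeta_j(t)=\sum_ke_{j,k}t^k$ and $\zeta_J=\prod_{j\in J}\zeta_j$. Define a linear functional $\Phi$ on $R_0$ which vanishes on monomials of degree less than $n$ and satisfies
$$
\Phi\left(\zeta_1(t_1)\cdots\zeta_n(t_n)\right)=G(t_1,\dots,t_n)
$$
coefficient by coefficient. Let $R$ be the quotient of $R_0$ by the ideal $\{x:\Phi(xR_0)=0\}$. By ii) of Lemma \ref{laurent} the image of $\zeta_J$ is in $R[t]$ when $J\in\mathcal H$. By i) this fails for $J=\{1,\dots,n\}$.

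Set $\eta_i=\sum_{j\in C_i}\zeta_j$. As $\zeta_j^2=0$, the product $\eta^w$ equals $w_1!\cdots w_s!$ times the sum of the $\zeta_J$ with $J$ of type $w$. Thus $\eta^w\in R[t]$ for $w\in\Sigma$, while $\eta^c\notin R[t]$. Take $d>nK$ and $f_i(z)=1+z^d\eta_i(z^{-1})$. Then $f^w$ is the sum of $z^{d|w|}\eta^w(z^{-1})$ and terms of degree less than $d|w|$, and (\ref{degrees}) follows.

\smallskip
b) Let $g_1,\dots,g_k$ be non-zero generators of $\Sigma$. By R\'edei's theorem, finitely many relations $\sum_j\alpha_jg_j=\sum_j\beta_jg_j$ present $\Sigma$. Let $B=\prod_jBU(d|g_j|)$, with universal bundles $E_j$, and write $E_\alpha=\bigoplus_jE_j^{\oplus\alpha_j}$. Let $W\to B$ be the bundle whose fibre consists of a choice, for each relation, of a unitary between the fibres of $E_\alpha$ and $E_\beta$. Over $W$ the $E_j$ satisfy the relations, so they define bundles $E(w)$ of rank $d|w|$, additive in $w$.

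The kernel of $H^*(B;\mathbb Q)\to H^*(W;\mathbb Q)$ is the ideal $I$ generated by the differences $c_i(E_\alpha)-c_i(E_\beta)$ of Chern classes. Indeed, $W$ is a homotopy pullback of a product of diagonal maps $BU(r)\to BU(r)\times BU(r)$. Such a map has the relative Sullivan model $\mathbb Q[c_i,c_i']\otimes\bigwedge(y_i)$ with $dy_i=c_i-c_i'$. By the model for pullbacks, \cite[\S15(c)]{FHT}, the cohomology of $W$ is computed by the Koszul complex over $H^*(B;\mathbb Q)$ of the generators of $I$. An element of $H^*(B;\mathbb Q)$ is a boundary in this complex exactly when it lies in $I$.

Write $c_z$ for the Chern polynomial. The ring $H^*(B;\mathbb Q)$ is polynomial in the Chern classes of the $E_j$, so by (\ref{degrees}) it has a homomorphism to $R$ sending $c_z(E_j)$ to $f^{g_j}$. This homomorphism annihilates $I$. Since $f^b/f^a=f^c$, it follows that for some $i>d|c|$ the coefficient of $z^i$ in $c_z(E(b))/c_z(E(a))$ is non-zero in $H^{2i}(W;\mathbb Q)$. It remains non-zero on a compact subset of $W$ carrying a cycle which detects it. Over this subset $E(a)$ does not embed in $E(b)$, because a complement would have rank $d|c|$ and a non-zero $i$'th Chern class.
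\end{proof}

The monoids in Lemma \ref{bundles} are cancellative. The next lemma removes this restriction by spreading each relation over a sequence of levels. Given projections $p_1,\dots,p_s$ and $w\in\mathbb N^s$, we write $p_w=\bigoplus_ip_i^{\oplus w_i}$.

\begin{lemma}\label{unfold} Let $M$ be the quotient of $\mathbb N^s$ by finitely many relations $r_j=r_j'$, where $r_j,r_j'\ne0$. Let $a,b\in\mathbb N^s\setminus\{0\}$ be such that $a\not\le b$ in $M$. There is a unital $C^*$-algebra $B$ with projections $p_1,\dots,p_s$ of sum $1$ such that $p_{r_j}\sim p_{r_j'}$ for all $j$, and $p_a\not\preceq p_b$.
\end{lemma}
\begin{proof} Let $x_1,\dots,x_s$ be the basis of $\mathbb N^s$, and let $\mathcal R$ consist of the pairs $(x_i,x_i)$, $(r_j,r_j')$ and $(r_j',r_j)$. Fix $L\ge1$ and write the elements of $(\mathbb Z^s)^{L+1}$ as polynomials $\sum_{l=0}^L\tau^lw_l$. Let $\Sigma$ be the submonoid generated by the $x_i$ and by
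$$
\tau^lr'-\tau^{l-1}r,\qquad(r,r')\in\mathcal R,\quad1\le l\le L .
$$
It contains all $\tau^lx_i$. Each of its elements has the form $w_0'+\sum_{l=1}^L(\tau^lw_l'-\tau^{l-1}w_l)$, where all the vectors are in $\mathbb N^s$ and $w_l=w_l'$ in $M$. If this were $\tau^Lb-a$ we would have
$$
w_1=a+w_0',\qquad w_{l+1}=w_l'\quad(1\le l<L),\qquad w_L'=b,
$$
and hence $a\le b$ in $M$. Therefore $\tau^Lb-a\notin\Sigma$.

For a large integer $C$, the functional $\delta(\sum_l\tau^lw_l)=\sum_lC^l|w_l|$ is positive on the generators of $\Sigma$ and on $\tau^Lb-a$. For large $K$ the injective linear map $v\mapsto v+K\delta(v)(1,\dots,1)$ takes all these elements into $\mathbb N^{s(L+1)}$. So Lemma \ref{bundles} provides bundles $E(w)$, $w\in\Sigma$, over a compact space $W$, such that $E(a)$ does not embed in $E(\tau^Lb)$. We identify bundles with their Hilbert modules of sections, and set
$$
H_i=E(x_i)\oplus\bigoplus_{l=1}^LE(\tau^lx_i-\tau^{l-1}x_i)\oplus l^2(C(W)) .
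$$
Let $H_i^l$ be the sum of the first $l+1$ summands, so that $H_i^l=H_i$ for $l>L$. The module $H_w=\bigoplus_iH_i^{\oplus w_i}$ inherits this filtration, and $H_w^l\simeq E(\tau^lw)$ for $l\le L$.

Consider $(r,r')\in\mathcal R$. Set $y_l=\tau^lr$ for even $l$ and $y_l=\tau^lr'$ for odd $l$, and filter
$$
H'=E(y_0)\oplus\bigoplus_{l=1}^LE(y_l-y_{l-1})\oplus l^2(C(W))
$$
in the same way. Group the summands in consecutive pairs, and use that $l^2(C(W))$ absorbs every bundle. This gives a unitary $H_r\to H'$ which matches the filtrations at all even levels, and a unitary $H_{r'}\to H'$ which matches them at all odd levels. Hence there is a unitary $v:H_r\to H_{r'}$ such that $v$ and $v^*$ raise the filtration by at most $2$.

Now let $L$ vary. Consider the bounded sequences $(T_L)$ of adjointable operators on $\bigoplus_iH_i$ for which there is a $c$, independent of $L$, such that $T_L$ and $T_L^*$ raise the filtration by at most $c$. Let $B$ be the norm closure of this $*$-algebra and $p_i$ the sequence of projections onto $H_i$. The unitaries $v$ show that $p_{r_j}\sim p_{r_j'}$. If $p_a\preceq p_b$, there are a $c\ge1$ and maps $T_L:H_a\to H_b$, each within $\frac12$ of an isometry, which raise the filtration by at most $c$. For $L=c$ the map $T_L$ is injective on each fibre and takes $H_a^0\simeq E(a)$ into $H_b^L\simeq E(\tau^Lb)$. This is impossible.
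\end{proof}

\emph{Proof of Proposition \ref{full}}: Suppose that $n\,m(X)\not\le N\,m(X)$. Choose clopen partitions $\mathcal P_k$ of $X$, with mesh tending to $0$, such that $\mathcal P_{k+1}$ refines $\mathcal P_k$ and $s\mathcal P_k$ for every free generator $s$. Let $M_k$ be the monoid with generators $\mathcal P_{k+1}$ and relations $P=sP$ for $P\in\mathcal P_k$, each side being written as the sum of its atoms. Since $m$ defines a homomorphism $M_k\to M$, we have $nX\not\le NX$ in $M_k$.

Lemma \ref{unfold} gives a unital $C^*$-algebra $B_k$ over which $1_n\not\preceq1_N$. It contains a unital image of the algebra spanned by the $1_P$, $P\in\mathcal P_{k+1}$. Adding up partial isometries we obtain unitaries in $B_k$ which conjugate $1_P$ to $1_{sP}$ for all $P\in\mathcal P_k$. Because $F$ is free, these data define a unital $*$-homomorphism
$$
C(X)\rtimes F\to\prod_kB_k\Big/\bigoplus_kB_k .
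$$
A subequivalence $1_n\preceq1_N$ over the quotient would lift to $B_k$ for large $k$. So there is none over $C(X)\rtimes F$. \qed

\section{Proof of the main result}

Three more lemmas are needed. For the first, let $F$ act on $X$ as in Proposition \ref{full}. Consider a square matrix $a$ whose entries are non-commutative $*$-polynomials in symbols $u_s$ and $1_P$, where $s$ is a free generator and $P$ is clopen. It can be evaluated in $C(X)\rtimes F$. It can also be evaluated on $l^2(\Omega)$ when $\Omega$ is a \emph{finite model}, by which we mean a finite $F$-set together with a map $\Omega\to X$. The map is not required to be equivariant.

\begin{lemma}\label{models} The norm of $a$ over $C(X)\rtimes F$ is at most the supremum of its norms in finite models.
\end{lemma}
\begin{proof} a) Take a faithful separable representation of infinite multiplicity. By multiplicity theory it acts on $L^2(X,\mu;l^2)$ for a quasi-invariant probability measure $\mu$, with $C(X)$ acting by multiplication and
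$$
(u_s\xi)(sx)=\delta_s(x)^{-1/2}c_s(x)\xi(x) .
$$
Here $\delta_s=d(\mu\circ s)/d\mu$, and $c_s:X\to U(l^2)$ is measurable. Since $F$ is free, any choice of the $c_s$ defines a representation. The union of the groups $U(k)$ is strongly dense in $U(l^2)$, so each $c_s$ is a pointwise limit of simple functions with values in this union. The norm is lower semi-continuous in the strong topology. It is therefore enough to treat a representation $\pi$ of the above form with $\mathbb C^k$ in place of $l^2$.

\smallskip
b) We use Maharam's skew product. Give $W=X\times S^{2k-1}\times(0,\infty)$ the product $\nu$ of $\mu$, the normalised surface measure and Lebesgue measure. The formula
$$
s(x,v,r)=\left(sx,\ c_s(x)v,\ r/\delta_s(x)\right)
$$
defines a $\nu$-preserving action of $F$. Let $U_s$ be the corresponding unitaries on $L^2(W)$. The maps $J_N:L^2(X,\mu;\mathbb C^k)\to L^2(W)$,
$$
(J_N\xi)(x,v,r)=\left(\frac k{2Nr}\right)^{1/2}\langle\xi(x),v\rangle\,1_{[-N,N]}(\log r),
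$$
are isometries which commute with $C(X)$. The functions $U_sJ_N\xi$ and $J_N\pi(u_s)\xi$ differ only by a shift of the interval $[-N,N]$ by $\log\delta_s$. Their difference tends to $0$ in norm by dominated convergence. Hence $\|\pi(a)\|$ is at most the norm of $a$ on $L^2(W)$.

\smallskip
c) Let $\xi$ be a column of integrable simple functions on $W$. When $a\xi$ is computed one symbol at a time, finitely many integrable simple functions occur. Choose a finite family $\mathcal E$ of disjoint sets of finite positive measure whose characteristic functions span a space containing all of them. Arrange also that each $1_P$ occurring in $a$ is constant on each $E\in\mathcal E$.

Let $\Omega$ be a disjoint union of sets $\Omega_E$ with $\lceil N\nu(E)\rceil$ elements, and map $\Omega_E$ to a point of $X$ lying under $E$. For each $s$ choose a partial injection of $\Omega$ which sends $\lfloor N\nu(E\cap s^{-1}E')\rfloor$ points of $\Omega_E$ into $\Omega_{E'}$ for all $E,E'$, and extend it to a permutation. For $\eta=\sum_E\eta_E1_E$ set $\tilde\eta=N^{-1/2}\sum_E\eta_E1_{\Omega_E}$. Then $\|\tilde\eta\|\to\|\eta\|$ as $N\to\infty$, and $\eta\mapsto\tilde\eta$ commutes with the relevant $1_P$.

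Suppose that both $\eta$ and $\eta'=U_s\eta$ are in the span. Then $\tilde\eta(z)=\tilde\eta'(sz)$ on the domain of the partial injection. Apart from a number of points bounded independently of $N$, its domain contains $\supp\tilde\eta$ and its range contains $\supp\tilde\eta'$. Thus $\|u_s\tilde\eta-\tilde\eta'\|=\|\tilde\eta-u_s^*\tilde\eta'\|\to0$. It follows that $\|a\tilde\xi\|\to\|a\xi\|$, which proves the lemma.
\end{proof}

A monoid is \emph{conical} when $a+b=0$ implies $a=b=0$. Wehrung, \cite{We1}, proved that every conical monoid order-embeds in a conical refinement monoid, which can be taken countable if the given one is. Combining this with Dobbertin's existence theorem for V-measures, \cite{Do}, and Vaught's back-and-forth theorem gives the following statement; see \cite[Chapter 4]{We2}.

\begin{thm}\label{WD} (Dobbertin, Wehrung) Let $M$ be a countable conical monoid and $0\ne\mathbf u\in M$. There are a monoid $M'\supseteq M$ whose order restricts to that of $M$, a zero-dimensional compact metric space $X$, and an $M'$-valued measure $m$ on $X$ with $m(X)=\mathbf u$, such that
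\begin{enumerate}
\item[i)] every decomposition $\mathbf u=a_1+\dots+a_r$ is given by a clopen partition of $X$, and
\item[ii)] clopen sets of equal measure are related by an $m$-preserving homeomorphism.
\end{enumerate}
\end{thm}

In what follows graphs have no loops or multiple edges, and $|\Lambda|$ is the number of vertices of $\Lambda$. Fix an integer $D$ such that $D-1$ is a prime congruent to $1$ modulo $4$ and $2\sqrt{D-1}\le D/100$. Set
$$
\epsilon=\frac1{400(D^2+1)} .
$$
By \cite{LPS} there are arbitrarily large connected $D$-regular graphs $\Lambda$ with girth at least $\frac23\log_{D-1}|\Lambda|$ and second eigenvalue at most $2\sqrt{D-1}$. We call them \emph{base graphs}. The eigenvalue bound implies that
\begin{equation}\label{sparse}
\text{a set $A$ of at most $|\Lambda|/100$ vertices spans at most $D|A|/100$ edges.}
\end{equation}
We give each edge of a base graph a reference direction.

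\begin{lemma}\label{expander} Let $\Lambda$ be a base graph and $F$ the free group on its edges. There are an action of $F$ on a zero-dimensional compact metric space $X$ and a clopen set $P_e\subseteq X$ for each edge $e$, such that
\begin{enumerate}
\item[i)] for every vertex $v$,
$$
\sum_{e\text{ starts at }v}1_{X\setminus P_e}+\sum_{e\text{ ends at }v}1_{eP_e}<\frac D2,
$$
\item[ii)] $1_{N+1}\not\preceq1_N$ over $C(X)\rtimes F$ when $1\le N\le\epsilon|\Lambda|$.
\end{enumerate}
\end{lemma}
\begin{proof} Set $n=|\Lambda|$. An orientation of the edges \emph{satisfies} a vertex when fewer than $D/2$ edges point to it. Let $M$ be the monoid with a generator $[v,\omega]$ for each vertex $v$ and each orientation $\omega$ of the edges at $v$ which satisfies $v$. For each edge, with end points $v,w$, and each of its two orientations $\vec e$, we impose the relation
\begin{equation}\label{move}
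\sum_{\omega\ni\vec e}[v,\omega]=\sum_{\omega\ni\vec e}[w,\omega] .
\end{equation}
Both sides are non-zero, so $M$ is conical. The element $\mathbf u=\sum_\omega[v,\omega]$ does not depend on $v$. We show that $(N+1)\mathbf u\not\le N\mathbf u$, by an argument of the kind used for space lower bounds in proof complexity, cf. \cite{ABRW}.

\smallskip
a) Call a set $A$ of vertices \emph{closed} if every vertex outside it has at most $D/10$ neighbours in it. The least closed set $\overline A$ containing $A$ is obtained by adding offending vertices one at a time. If $0<|A|\le n/200$ then $|\overline A|\le2|A|$, since $|A|$ additions would contradict (\ref{sparse}).

Let $A\subseteq B$, with $A$ closed and $|B|\le n/100$. Then an orientation satisfying $A$ can be altered, on edges not meeting $A$, so as to satisfy $B$. Indeed, by (\ref{sparse}) every non-empty subset of $B\setminus A$ has a vertex with at most $D/50$ neighbours in that subset. Removing such vertices successively, we can orient the edges inside $B\setminus A$ with all in-degrees at most $D/50$. Orient the edges from $B\setminus A$ to the complement of $B$ outwards. The in-degrees on $B\setminus A$ are then at most $D/10+D/50$.

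\smallskip
b) For a formal sum $x$ of generators, let $\supp x$ be the set of vertices occurring in it. For an orientation $o$, let $x(o)$ be the number of terms of $x$ which agree with $o$. Call $x$ \emph{exact} if $|\supp x|\le(D^2+1)N$ and $x(o)=N$ for every $o$ which satisfies $\overline{\supp x}$. The sum $N\sum_\omega[v,\omega]$ is exact.

Let $x$ be exact and let $x'$ result from $x$ by one use of (\ref{move}). The set $\supp x\cup\supp x'$ has at most $n/400+1\le n/200$ elements, so its closure $B$ has at most $n/100$. For every $o$ satisfying $B$ we have $x'(o)=x(o)=N$. By a), the equation $x'(o)=N$ then holds for every $o$ satisfying $\overline{\supp x'}$.

Next let $A\subseteq\supp x'$ be a maximal subset with mutual distances at least $3$. It is closed, and $|\supp x'|\le(D^2+1)|A|$. Choose a term of $x'$ at each vertex of $A$. By a) there is an $o$ which satisfies $B$ and agrees with all the chosen terms. Hence $|A|\le x'(o)=N$, and $x'$ is exact.

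Thus every formal sum $x$ representing $N\mathbf u$ is exact. By a) some orientation satisfies $\overline{\supp x}$, so $x$ cannot contain $(N+1)\sum_\omega[v,\omega]$. This proves that $(N+1)\mathbf u\not\le N\mathbf u$.

\smallskip
c) Apply Theorem \ref{WD}. For each $v$ choose a clopen partition $X=\bigsqcup_\omega X_{v,\omega}$ with $m(X_{v,\omega})=[v,\omega]$. For an edge $e$ with reference direction from $v$ to $w$, set $P_e=\bigcup_{\omega\ni e}X_{v,\omega}$. By (\ref{move}), used for both orientations, we can let $e$ act by an $m$-preserving homeomorphism of $X$ taking $P_e$ onto $\bigcup_{\omega\ni e}X_{w,\omega}$. On $X_{v,\omega}$ the function in i) is the in-degree of $v$ in $\omega$, so i) holds. Proposition \ref{full} gives ii).
\end{proof}

Let $S$ be a finite set. An \emph{$S$-labelling} of a graph assigns to each directed edge a letter of $S\sqcup S^{-1}$, with inverse letters on opposite directions. It is \emph{reduced} when the edges starting at any one vertex have distinct labels. A path is \emph{simple} when it repeats no vertex, and a \emph{cycle} is a closed path of length at least $3$ with no repetition other than its end points. The next lemma is a variant of results in \cite{Ol} and \cite{Gru} which permits the graphs to contain copies of one another.

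\begin{lemma}\label{cancel} Let $Z_0,Z_1,\dots$ be connected graphs with reduced $S$-labellings. Assume that whenever a cycle $c$ in one of them begins with a simple path $\alpha$ of length at least $|c|/10$, every simple path in any $Z_l$ with the same label as $\alpha$ is the beginning of a closed path with the same label as $c$. Let $\Gamma$ be the group with generators $S$ whose relators are the labels of all cycles in all $Z_k$. Then the label-preserving maps from $Z_k$ to the Cayley graph of $\Gamma$ are isometric.
\end{lemma}
\begin{proof} The \emph{weight} of a van Kampen diagram is the sum of the perimeters of its faces. By van Kampen's lemma, a word bounds a diagram of weight at most $L$ exactly when it is freely equal to a product of conjugates of relators of total length at most $L$. In particular this holds for the label of a closed path of length $L$ in any $Z_k$.

If the lemma fails, there are a path $\gamma$ from $x$ to $y$ in some $Z_k$, a word $v$ with $|v|<d(x,y)$, and a diagram $\mathcal D$ whose boundary has two sides, one labelled like $\gamma$ and the other by $v$. Choose such a counterexample of least weight and, subject to this, with the fewest edges.

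\smallskip
a) The boundary of each face is embedded in $\mathcal D$. Otherwise a proper subpath of its cycle has a label which bounds a subdiagram omitting that face, and this is a smaller counterexample with $v$ empty. Similarly, if a proper subpath of the cycle of a face has the same label as a path $\beta$ in some $Z_l$, then $\beta$ is simple. For the label of a closed part of $\beta$ would bound a diagram of weight less than the perimeter of the face.

\smallskip
b) The diagram is a topological disc. It is not a point or a single edge, since the labellings are reduced. Suppose it has a cut vertex, which the boundary then visits twice. If both visits are on the $v$-side, delete the part between them. If both are on the $\gamma$-side, the part of $\gamma$ between them is closed by minimality, and again it can be deleted. If there is one on each side, the triangle inequality shows that one of the two halves is a counterexample. Each case contradicts minimality.

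\smallskip
c) A face of perimeter $L$ shares no arc of length at least $L/10$ with another face. Otherwise the hypothesis lets us read both boundaries in one $Z_l$ so that they agree along the arc. Erasing the arc leaves a face labelled by a closed path which is shorter than the sum of the two perimeters, and the weight can be lowered. Nor does the face share such an arc with the $\gamma$-side, since by a) and the hypothesis we could then reroute $\gamma$ around the face and delete it. Finally, it shares no arc longer than $L/2$ with the $v$-side, since we could then shorten $v$ and delete the face.

\smallskip
By c), a face with no edge on the boundary of $\mathcal D$ has more than six arcs. Greendlinger's lemma, \cite[Chapter V, \S4]{LS}, gives a face whose boundary consists of one outer arc and at most three arcs shared with other faces. If its perimeter is $L$, the outer arc is longer than $7L/10$. If that arc contains the entire $\gamma$-side, then $|\gamma|<L/10<|v|$, which is absurd. Otherwise it meets the $\gamma$-side in at most two arcs and the $v$-side in one. The latter is longer than $L/2$, contrary to c).
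\end{proof}

\emph{Proof of Theorem \ref{main}}. Set $\Delta=2D+3$ and
$$
S=S_0\sqcup\{b_1,\dots,b_{D+2}\}\sqcup\{t\},\qquad\text{where }\#S_0=\sigma=\Delta^{600}.
$$
A \emph{decorated graph} is a graph of degree at most $\Delta$, with a reduced $S$-labelling not using $t$, and with the following further data: an orientation of the edges, called the \emph{flow}; a set of \emph{marked} vertices; and vertex colourings $\kappa_i$ with values in $\{1,\dots,\Delta^{i+1}\}$ for $i\ge1$. A vertex is \emph{deficient} when its out-degree in the flow is at most its in-degree. A finite decorated graph always has a deficient vertex.

The \emph{state} of a vertex records its mark, its colours, the labels of the edges starting at it, and the direction of the flow on each of them. The possible states form a zero-dimensional compact metric space $K$. On the $l^2$-space of the vertices, let $\theta_s$ be the partial isometry which moves along the edges labelled $s$. For clopen $C\subseteq K$, let $\chi_C$ be the projection onto the vertices with state in $C$. We write $\chi_{\rm m}$ and $\chi_{\rm d}$ for the projections onto the marked and the deficient vertices. A \emph{rule} is a non-commutative $*$-polynomial over $\mathbb Q+i\mathbb Q$ in the symbols $\theta_s$ and $\chi_C$. Choose a sequence $T_1,T_2,\dots$ containing every rule, such that $T_k$ involves no colour beyond $\kappa_k$.

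The theorem will be deduced from the existence of the following graphs.

\begin{assert}\label{assert} There are finite connected decorated graphs $Z_0,Z_1,\dots$, where $Z_0$ is one marked vertex, with these properties.
\begin{enumerate}
\item[i)] They satisfy the hypothesis of Lemma \ref{cancel}.
\item[ii)] For $i\le k$, the colouring $\kappa_i$ separates distinct vertices of $Z_k$ at distance at most $i$.
\item[iii)] For each $j$ there is a $d_j$ such that, for all $k\ge j$, every vertex of $Z_k$ is within distance $d_j$ of a \emph{copy} of $Z_j$. This means a subgraph isomorphic to $Z_j$, with the same labels, flow, marks and first $j$ colours, which meets the remaining edges only at vertices that are deficient in $Z_j$.
\item[iv)] For $k\ge1$ there is a unit vector $\xi_k\in l^2(Z_k)$, supported at distance more than $k+\deg T_k$ from all deficient vertices, such that $\|\chi_{\rm m}T_k\xi_k\|<\frac12$.
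\end{enumerate}
\end{assert}

Granting this for the moment, let $\Gamma$ be the group of Lemma \ref{cancel}. It acts on the compact space $(K\sqcup\{*\})^\Gamma$ by $(gy)(h)=y(g^{-1}h)$. Write $\supp y=\{g:y(g)\ne*\}$. Embedding $Z_k$ in the Cayley graph and recording the states gives a point $y_k$ of this space. Let $Y'$ consist of those limits of sequences $g_iy_{k_i}$, with $k_i\to\infty$, which have non-empty support and no deficient state. By iv), $Y'$ is non-empty. It is locally compact and invariant, and the compact open set $\{y\in Y':1\in\supp y\}$ meets every orbit. Zorn's lemma therefore gives a minimal non-empty closed invariant subset $Y\subseteq Y'$. Set
$$
Y_0=\{y\in Y:1\in\supp y\},\qquad U=\{y\in Y_0:y(1)\text{ is marked}\} .
$$

For $y\in Y$ the states make $\supp y$ a decorated graph. Passing to the limit in Lemma \ref{cancel}, we see that it is connected and that its path metric is the word metric of $\Gamma$. By ii), distinct vertices have distinct states, so the action on $Y$ is free. Hence $A=C_0(Y)\rtimes_r\Gamma$ is simple, by \cite{ArS}. By iii), $\supp y$ contains a copy of every $Z_j$. In particular $U\ne\emptyset$.

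For $s\in S\sqcup S^{-1}$, let $P_s$ (respectively $Q_s$) be the set of $y\in Y_0$ in which an edge labelled $s$ starts at $1$ and the flow on it leaves (respectively enters) $1$. Then $s^{-1}P_s=Q_{s^{-1}}$. Since there are no deficient vertices,
$$
\sum_s1_{P_s}\ge1_{Y_0}+\sum_s1_{Q_s} .
$$
An invariant Radon measure must therefore vanish on $Y_0$, and hence on $Y$. The same formulas show that the projection $\bigoplus_s1_{P_s}$ is infinite. No relator involves $t$, so there is a homomorphism $\Gamma\to\mathbb Z$ which sends $t$ to $1$ and the other generators to $0$. It is constant on each support, and so the sets $t^jY_0$ are disjoint. Thus $Y$ is not compact, and $\bigoplus_s1_{P_s}$ is equivalent to a projection in $C_0(Y)$. If $Y$ had an isolated point it would be a single discrete orbit, with invariant counting measure. So $Y$ is the non-compact Cantor set.

We now show that $q=1_U$ is finite. Let $p=1_{Y_0}$. Rules can be evaluated in $pAp$, by
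$$
\theta_s=u_s^*1_{P_s\cup Q_s},\qquad\chi_C=1_{\{y\,:\,y(1)\in C\}} .
$$
For a word $w$, the corresponding product of the $\theta_s$ is $\theta_w=u_w^*1_{Y_w}$, where $Y_w$ is the set of $y\in Y_0$ in which $w$ labels a path from $1$. As supports are connected, the functions $\theta_w^*\chi_C\theta_w$ separate the points of $Y_0$. As they are isometrically embedded, $Y_0\cap gY_0$ is the union of the $Y_w$ over the finitely many shortest words $w$ representing $g$. It follows that the rules are dense in $pAp$.

In a simple $C^*$-algebra every projection is subequivalent to any given infinite projection, \cite{Cu}. So if $q$ were infinite there would be a $v\in qAp$ with $v^*v=p$, and a $k$ with $\|v-T_k\|<\frac12$. Fix $y\in Y$ and represent $A$ on $l^2(\Gamma)$ by $f\delta_g=f(g^{-1}y)\delta_g$ and $u_h\delta_g=\delta_{gh^{-1}}$. The range of $p$ is $l^2(\supp y)$, and there each rule acts as it does on any decorated graph. Place $\xi_k$ on a copy of $Z_k$ in $\supp y$. The computation of $qT_k\xi_k$ meets no vertex which is deficient in $Z_k$, so it gives the same result as in $Z_k$. Hence
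$$
1=\|v\xi_k\|\le\|qT_k\xi_k\|+\|v-T_k\|<1 .
$$
This contradiction shows that $q$ is finite.

\smallskip
Only Assertion \ref{assert} is left. Suppose $Z_0,\dots,Z_{k-1}$ have been constructed. We shall obtain $Z_k$ as a covering of a graph $\Xi_k$, which consists of a large base graph with copies of the earlier $Z_j$ attached. The construction also maintains the following: the deficient vertices of $Z_j$ have degree at most $D+1$, and no edge labelled by one of $b_1,\dots,b_{D+2}$ starts at them.

Take a base graph $\Lambda$ with $n$ vertices, where $n$ is very large in terms of the earlier data, and set
$$
L_k=\left\lfloor\tfrac1{20}\log_\Delta n\right\rfloor .
$$
The girth of $\Lambda$ is at least $10L_k$. We require in particular that $L_k$ exceeds $k$, all earlier $L_j$, and $4\sum_{j<k}(|Z_j|+1)$. The edges of $\Lambda$ will be called \emph{base edges}.

\smallskip
a) \emph{Attaching the copies.} To attach a copy of $Z_j$, we join each of its deficient vertices to $\Lambda$ by $D+2$ new edges, called \emph{links}. In the direction towards $\Lambda$ they are labelled $b_1,\dots,b_{D+2}$, and this is also the direction of the flow. Each vertex of $\Lambda$ will receive at most one link. The degrees then stay at most $\Delta$, and no vertex of an attached copy is deficient. Let $e_j$ be the number of links of one copy of $Z_j$, and set $r_j=2^{j+3}(|Z_j|+1)$.

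We attach the copies of $Z_0,\dots,Z_{k-1}$ in this order. Let $G_j$ be the graph just before the copies of $Z_j$ are attached. In this paragraph and the next, distances are taken in $G_j$, and a set is \emph{$\rho$-dense} if every vertex of $\Lambda$ is within distance $\rho$ of it. Suppose we have a $\rho_j'$-dense set $W_j'$ of vertices of $\Lambda$ without links; at the start $W_0'$ consists of all vertices and $\rho_0'=0$. Let $W_j$ be a maximal $r_j$-separated subset of $W_j'$. It is $\rho_j$-dense for $\rho_j=\rho_j'+r_j$, so $|W_j|\ge n\Delta^{-\rho_j-1}$. Let $R_j$ be the least integer greater than $2\rho_j+1$ such that
$$
\frac{3(e_j+2)}{R_j}\le\frac12\Delta^{-\rho_j-1}\qquad\text{and}\qquad\frac{3|Z_j|}{R_j}\le2^{-j-1}\epsilon .
$$

Choose maximal $R_j$-separated subsets $N_j\subseteq W_j$ and $W_{j+1}'\subseteq W_j\setminus N_j$. Each has at most $3n/R_j$ elements, as is seen by placing disjoint balls of $\Lambda$ around its points. For $x\in N_j$ some vertex of $\Lambda$ has distance exactly $\rho_j+1$ from $x$, so $x$ is within $2\rho_j+1$ of $W_j\setminus N_j$. Hence $W_{j+1}'$ is $\rho_{j+1}'$-dense for $\rho_{j+1}'=3\rho_j+1+R_j$. Note that all these constants depend only on $Z_0,\dots,Z_j$.

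For each $x\in N_j$ in turn, attach a copy of $Z_j$ whose first link ends at $x$. Add its other links one at a time. Let each of them end at an unused vertex of $W_j\setminus(N_j\cup W_{j+1}')$ whose distance from the start of the link, in the graph built so far, is at least $10L_k$. At least $\frac12n\Delta^{-\rho_j-1}$ such vertices are unused, and the distance condition excludes at most $\Delta\sqrt n$. So the choice is possible when $n$ is large.

Let $\Xi_k$ be the resulting connected graph. Its marked vertices are those of the copies. It has the following properties.
\begin{enumerate}
\item[(A1)] The copies contain at most $\epsilon n$ vertices in all. In particular $|\Xi_k|\le2n\le\Delta^{41L_k}$.
\item[(A2)] A cycle of length less than $10L_k$ lies in one of the copies.
\item[(A3)] Every vertex of $\Lambda$ is within $\rho_j+R_j+1$ of a copy of $Z_j$, for each $j<k$.
\item[(A4)] A simple path takes at least $r_j$ steps between two separate visits to attached copies of graphs $Z_i$ with $i\ge j$.
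\item[(A5)] At least half the edges of any simple path of length $L_k$ are base edges.
\end{enumerate}
For (A2), consider the link on the cycle which was added last. For (A4), note that between consecutive visits the path joins two distinct points of $W_j$ inside $G_j$. By (A4), the number of edges in (A5) which are not base edges is at most
$$
\sum_{j<k}\left(1+\frac{L_k}{r_j}\right)(|Z_j|+1)\le\frac{L_k}2 .
$$

For $i\le k$, retain $\kappa_i$ on the attached copies of the $Z_j$ with $j\ge i$. By (A4) this causes no conflict between vertices at distance at most $i$. A ball of radius $i$ has at most $\Delta^{i+1}$ vertices, so $\kappa_i$ extends greedily to $\Xi_k$ without such conflicts. For $i>k$ set $\kappa_i=1$.

\smallskip
b) \emph{Labelling the base edges.} We label them from $S_0$ so that
\begin{enumerate}
\item[(B1)] the labelling of $\Xi_k$ is reduced;
\item[(B2)] for $1\le j<k$, no simple path of length $L_j$, at least half of whose edges are base edges, has the label of a path in $\Xi_j$;
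\item[(B3)] distinct simple paths of length $L_k$ have distinct labels.
\end{enumerate}
Choose the labels in the reference directions independently and uniformly. We use the Lov\'asz local lemma in the following form. Suppose each of finitely many events $E$ depends only on a non-empty set $V_E$ of independent variables, and that for every variable $e$,
\begin{equation}\label{lll}
\sum_{E\,:\,e\in V_E}2^{|V_E|}\,\mathbb P(E)\le\frac12 .
\end{equation}
Then with positive probability none of the events occurs. This is \cite[Lemma 5.1.1]{AS} with the weights $2^{|V_E|}\mathbb P(E)$.

For (B1), exclude that two adjacent base edges get the same letter. These events contribute at most $8D/\sigma$ to (\ref{lll}).

For (B2), write $L=L_j$. At most $2L\Delta^L$ of the paths pass through $e$. There are at most $\Delta^{42L}$ paths of length $L$ in $\Xi_j$, and a given label is matched with probability at most $\sigma^{-L/2}$. The contribution is at most $\Delta^{44L}\sigma^{-L/2}\le\Delta^{-L}$.

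For (B3), write $L=L_k$. In a reduced labelling, distinct paths with the same label have different undirected edges in every position. So it suffices to consider such pairs of simple paths, and there are at most $\Delta^{84L}$ of them. By (A5), equality of their labels imposes at least $L/2$ equations, each of probability at most $1/\sigma$. Each variable occurs in at most two equations, so at least $L/6$ of them involve disjoint sets of variables. The contribution is at most $4^L\Delta^{84L}\sigma^{-L/6}\le\Delta^{-L}$.

Since the $L_j$ are distinct positive integers, (\ref{lll}) holds and the labelling exists.

\smallskip
c) \emph{The covering and its flow.} Take $F$, $X$ and the sets $P_e$ from Lemma \ref{expander}. A finite model $\Omega$ defines a covering of $\Xi_k$ with vertex set $\Xi_k\times\Omega$. A base edge $e$ from $v$ to $w$ lifts to edges from $(v,z)$ to $(w,ez)$, and the lifts of all other edges leave $z$ unchanged. On the lift of $e$ starting at $(v,z)$, let the flow follow the reference direction exactly when $z$ is mapped into $P_e$. Pull back all other decorations from $\Xi_k$.

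On $\mathbb C^{|\Xi_k|}\otimes l^2(\Omega)$ each $\theta_s$ is a matrix with entries among $0,1,u_e,u_e^*$. Each $\chi_C$ is a diagonal matrix of polynomials in the $1_{P_e}$ and the $u_e1_{P_e}u_e^*$. These formulas do not depend on $\Omega$, and we use them to evaluate rules in matrices over $C(X)\rtimes F$ as well. There $\chi_{\rm d}=0$: by i) of Lemma \ref{expander} the base edges at a vertex contribute at least $2$ to the out-degree minus the in-degree, since $D$ is even, and there is at most one link. Also $\chi_{\rm m}\sim1_N$, where $1\le N\le\epsilon n$ by (A1). Since $|\Xi_k|>N$, part ii) of Lemma \ref{expander} shows that $T_k^*\chi_{\rm m}T_k$ is not invertible.

Let $\lambda\ge1$ be a bound for $\|T_k\|^2$ which is valid whenever the symbols are contractions, and consider
$$
\chi=\prod_{|w|\le k+\deg T_k}\left(1-\theta_w^*\chi_{\rm d}\theta_w\right),\qquad a=\chi\left(\lambda-T_k^*\chi_{\rm m}T_k\right)\chi .
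$$
Over $C(X)\rtimes F$ we have $\chi=1$ and $\|a\|=\lambda$. By Lemma \ref{models} there is a finite model in which the positive operator $a$ has an eigenvalue greater than $\lambda-\frac14$. We can choose a unit eigenvector $\xi$ supported in one component of the covering. It satisfies $\chi\xi=\xi$ and $\|\chi_{\rm m}T_k\xi\|<\frac12$.

Let $Z_k\to\Xi_k$ be the finite connected regular covering given by the kernel of the monodromy of this component. Pull back the decorations and $\xi$ to $Z_k$, and normalise the vector. Pulling back intertwines all rules, so iv) holds. Loops inside the attached copies have trivial monodromy, so the covering is trivial over each copy. The deficient vertices of $Z_k$ lie over $\Lambda$, and hence they have the properties we set out to maintain.

By (A2) and the triviality over the copies, a simple path in $Z_k$ of length less than $10L_k$ projects to a simple path in $\Xi_k$, and a cycle of length less than $10L_k$ lies over a copy. The first fact gives ii). From (A3) and induction we get iii), with $d_j=\rho_j+R_j+1+\sum_{i<j}|Z_i|$.

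\smallskip
d) \emph{The cancellation condition.} Having constructed all the $Z_k$, we verify i). The \emph{blocks} of $Z_k$ are $Z_k$ itself and, recursively, the blocks of the lifted copies. A block has \emph{type} $j$ when it is a copy of $Z_j$. Any two blocks are nested or disjoint. The \emph{depth} of a vertex is the number of blocks containing it. Along an edge labelled $b_i$ the depth drops by one, and along an edge labelled from $S_0$ it is constant.

Call an edge of a path \emph{principal} if both its end points have the least depth occurring on the path. The positions of the principal edges are determined by the label of the path. If the smallest block containing the path has type $i\ge1$, the principal edges are exactly those which lie over base edges of $\Xi_i$.

Let $c$ and $\alpha$ be as in Lemma \ref{cancel}, and let $\beta$ be a simple path with the same label as $\alpha$. Let $j$ be the type of the smallest block containing $c$. Then $|c|\ge10L_j$, so we may take the initial segments $\alpha_0$ and $\beta_0$ of length $L_j$. The path $\alpha_0$ projects to a simple path in $\Xi_j$. By (A5) at least half its edges are principal, and hence the same is true of $\beta_0$.

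Let $i$ be the type of the smallest block containing $\beta_0$. We cannot have $i<j$, since then $|Z_i|<L_j$. So $\beta_0$ projects to a simple path in $\Xi_i$, at least half of whose edges are base edges. By (B2) we cannot have $i>j$. Thus $i=j$, and by (B3) the projections of $\alpha_0$ and $\beta_0$ coincide. Since $Z_j\to\Xi_j$ is regular, a label-preserving isomorphism between the two blocks takes $\alpha_0$ to $\beta_0$. It takes $c$ to a closed path, and this path begins with $\beta$ because the labelling is reduced. This establishes i), and with it Assertion \ref{assert} and Theorem \ref{main}. \qed

\begin{thebibliography}{WWWW}

\bibitem[ABRW]{ABRW} M. Alekhnovich, E. Ben-Sasson, A. Razborov and A. Wigderson, {\em Space complexity in propositional calculus}, SIAM J. Comput. {\bf 31} (2002), 1184--1211.

\bibitem[AS]{AS} N. Alon and J. Spencer, {\em The Probabilistic Method}, 4th ed., Wiley, 2016.

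\bibitem[AE]{AE} P. Ara and R. Exel, {\em Dynamical systems associated to separated graphs, graph algebras, and paradoxical decompositions}, Adv. Math. {\bf 252} (2014), 748--804.

\bibitem[AG]{AG} P. Ara and K. R. Goodearl, {\em $C^*$-algebras of separated graphs}, J. Funct. Anal. {\bf 261} (2011), 2540--2568.

\bibitem[ArS]{ArS} R. J. Archbold and J. S. Spielberg, {\em Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. {\bf 37} (1994), 119--124.

\bibitem[BP]{BP} P. Boldrini and A. Prasad, {\em Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

\bibitem[BL]{BL} C. B\"onicke and K. Li, {\em Ideal structure and pure infiniteness of ample groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems {\bf 40} (2020), 34--63.

\bibitem[Cu]{Cu} J. Cuntz, {\em $K$-theory for certain $C^*$-algebras}, Ann. of Math. {\bf 113} (1981), 181--197.

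\bibitem[Do]{Do} H. Dobbertin, {\em Refinement monoids, Vaught monoids, and Boolean algebras}, Math. Ann. {\bf 265} (1983), 473--487.

\bibitem[ET]{ET} G. Elek and \'A. Tim\'ar, {\em The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, {\em Rational Homotopy Theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem[GHK]{GHK} S. Geffen, S. Hua and J. Kranz, {\em Dynamical comparison for local homeomorphisms}, arXiv:2608.13000.

\bibitem[Gr]{Gr} M. Gromov, {\em Random walk in random groups}, Geom. Funct. Anal. {\bf 13} (2003), 73--146.

\bibitem[Gru]{Gru} D. Gruber, {\em Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. {\bf 367} (2015), 2051--2078.

\bibitem[KMR]{KMR} J. Kellerhals, N. Monod and M. R\o rdam, {\em Non-supramenable groups acting on locally compact spaces}, Doc. Math. {\bf 18} (2013), 1597--1626.

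\bibitem[KM]{KM} D. Keuppens and D. Mart\'inez, {\em A groupoid model for R\o rdam's finite--infinite $C^*$-algebra}, arXiv:2610.01543.

\bibitem[LMW]{LMW} C. Liu, X. Ma and J. Wu, {\em Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, {\em Ramanujan graphs}, Combinatorica {\bf 8} (1988), 261--277.

\bibitem[LuS]{LuS} A. Lubotzky and Y. Shalom, {\em Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. {\bf 347} (2004), 173--189.

\bibitem[LS]{LS} R. C. Lyndon and P. E. Schupp, {\em Combinatorial Group Theory}, Springer, 1977.

\bibitem[Ol]{Ol} Y. Ollivier, {\em On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin {\bf 13} (2006), 75--89.

\bibitem[Os]{Os} D. Osajda, {\em Small cancellation labellings of some infinite graphs and applications}, Acta Math. {\bf 225} (2020), 159--191.

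\bibitem[RaS]{RaS} T. Rainone and A. Sims, {\em A dichotomy for groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems {\bf 40} (2020), 521--563.

\bibitem[R1]{R1} M. R\o rdam, {\em Classification of certain infinite simple $C^*$-algebras}, J. Funct. Anal. {\bf 131} (1995), 415--458.

\bibitem[R2]{R2} \bysame, {\em Classification of certain infinite simple $C^*$-algebras, III}, in Operator Algebras and Their Applications, Fields Institute Communications, 1997.

\bibitem[R3]{R3} \bysame, {\em A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. {\bf 191} (2003), 109--142.

\bibitem[RS]{RS} M. R\o rdam and A. Sierakowski, {\em Purely infinite $C^*$-algebras arising from crossed products}, Ergodic Theory Dynam. Systems {\bf 32} (2012), 273--293.

\bibitem[Th]{Th} K. Thomsen, {\em Pure infiniteness of the crossed product of an AH-algebra by an endomorphism}, arXiv:1010.0960.

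\bibitem[V]{V} J. Villadsen, {\em Simple $C^*$-algebras with perforation}, J. Funct. Anal. {\bf 154} (1998), 110--116.

\bibitem[We1]{We1} F. Wehrung, {\em Embedding simple commutative monoids into simple refinement monoids}, Semigroup Forum {\bf 56} (1998), 104--129.

\bibitem[We2]{We2} \bysame, {\em Refinement Monoids, Equidecomposability Types, and Boolean Inverse Semigroups}, Lecture Notes in Mathematics 2188, Springer, 2017.

\bibitem[Wi]{Wi} R. Willett, {\em A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same}, M\"unster J. Math. {\bf 8} (2015), 241--252.

\end{thebibliography}

\end{document}
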